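\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\An}{\mathcal A}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\LARGE\bf The Scaling Limit of Near-Critical 2D Percolation
in a Rough Random Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct scaling limits of near-critical site percolation on the
triangular lattice, with $p(x)-1/2$ of order $\lambda(x)\delta^{3/4}$,
when $\lambda$ is a random distribution. The law of the percolation given
$\lambda$ converges as the lattice spacing $\delta\to0$, provided that
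$\lambda$ is a sum of independent, symmetric, localized pieces of size at
most $\ell^{-s}$ at scale $\ell$, with $s<3/4$. This covers the Gaussian
free field, and the Gaussian fields with covariance $|x-y|^{-a}$ for every
$0<a<3/2$, the whole range in which the Weinrib--Halperin criterion
predicts that disorder is relevant. No renormalization of $\lambda$ is
needed, although the number of marked pivotal points diverges. The main
estimate is that a color-symmetric perturbation in a disc of radius $r$
changes macroscopic connection probabilities by at most $r^{2-o(1)}$,
compared with $r^{5/4}$ for a general perturbation.
\end{abstract}

\noindent{\bf Keywords:} scaling limits, percolation, near-critical,
correlated disorder, pivotal points.

\section{Introduction}\label{intro}

The macroscopic geometry of 2D percolation at and near its critical point
has become accessible through a sequence of works on the triangular
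lattice. For $p=1/2$, Schramm~\cite{schramm}, Smirnov~\cite{smirnov}, and
Camia and Newman~\cite{cn1,cn2} identified the limit, as the lattice
spacing $\delta\to0$, with a collection of $SLE_6$ loops. Camia, Fontes and
Newman~\cite{cfn} then proposed to describe the window
$p=1/2+\lambda\delta^{3/4}$ by placing Poissonian marks on the
macroscopically pivotal points and switching them as $\lambda$ varies.
Garban, Pete and Schramm~\cite{gps13,gps18} proved a version of this
proposal in the quad-crossing topology of~\cite{ss}, and Yao~\cite{yao}
recently obtained convergence of the loops. The parameter may also vary
continuously in space~\cite{gps18}. Garban, Holden, Sep\'ulveda and
Sun~\cite{ghss} replaced it by a Liouville measure with
$\gamma<2-\sqrt{5/2}$.

These constructions have one feature in common. In a bounded region, only
finitely many marks fall on the points that are pivotal at a given scale.
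This requires $\lambda$ to be at worst a measure. The purpose of this paper
is to construct the limit when $\lambda$ is a random \emph{distribution},
so that infinitely many switches of both signs must cancel.

Such fields arise from quenched disorder. Weinrib and
Halperin~\cite{wh,weinrib} predicted that disorder with correlations
decaying like $|x-y|^{-a}$ is relevant when $a<2/\nu=3/2$. For several
models with relevant independent disorder, Caravenna, Sun and
Zygouras~\cite{csz} showed that tuning the disorder to zero with $\delta$
produces a random continuum model. We obtain such a model for percolation
in correlated Gaussian disorder, for all $0<a<3/2$.

A heuristic count shows where the difficulty lies. Suppose that the part of
$\lambda$ at scale $\ell$ has size $\ell^{-s}$ (so $s=a/2$ in the Gaussian
case). It changes the connections in a box of side $\ell$ with probability
about $g=\ell^{3/4-s}$. There are $\ell^{-2}$ boxes, each pivotal with
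probability $\ell^{5/4}$. Symmetry cancels the mean effect to first order
in $g$, but the second order term $\ell^{-3/4}g^2$ is summable over scales
only if $s<3/8$. To reach every $s<3/4$, the exponent $5/4$ has to be
replaced by $2$. We show that color symmetry does this. The value $3/4$ is
the natural end of the problem: beyond it $\lambda\delta^{3/4}$ is
unbounded on the lattice.

Section~\ref{setting} recalls the results we use and states ours. The
estimate on color-symmetric perturbations is proved in Section~\ref{even}.
It uses the link between several radial $SLE$s and Dyson's Brownian motion
found by Cardy~\cite{cardy}. The exponent $2$ is the one that conformal
field theory assigns to the stress tensor. The polygons of that section are
close to the ``faces'' of~\cite{gps13}, and the return to the lattice is a
blow-up argument of the kind used in~\cite{simon}. In
Section~\ref{pivotal} we combine the estimate with the method of
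Kesten~\cite{kesten} to control pivotal sites in a rough field.
Section~\ref{cutoff} removes the small-scale cutoff. Finally,
Section~\ref{window} shows that the limit is nondegenerate and treats the
Gaussian fields.

Our results concern quad crossings. We do not treat the loop topology, the
borderline $s=3/4$, or the large-scale exponents of the limiting model.

\section{The Near-Critical Model}\label{setting}

\subsection{General Features}

We identify the sites of the triangular lattice of spacing $\delta$ with
hexagons, colored white (open) or black (closed). For a site $z$, let
$B(z,r)$ be the set of sites within distance $r$ of $z$. Put $B_r=B(0,r)$
and $\An(z;r,R)=B(z,R)\setminus B(z,r)$. An arm is a monochromatic crossing
of an annulus, and ``four arms'' always means four arms of alternating
colors. By convention, every arm event occurs when $R<10r$. Let
$\alpha_4(r,R)$ be the critical four-arm probability, and put
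\[
u_\delta=\delta^2/\alpha_4(\delta,1).
\]

Fix a bounded disc $D$ and numbers $t_1<\dots<t_m$. Let $\xi_x$ be
independent uniform $(0,1)$ labels. \emph{Percolation in the field $b$}
consists of $m$ coupled \emph{layers}, where $x$ is white in layer $i$ if
\begin{equation}\label{model}
\xi_x\le \tfrac12+u_\delta\,(b(x)+t_i).
\end{equation}

A quad is an embedding $Q:[0,1]^2\to D$. It is crossed if a white path in
it joins its left and right sides. The set of crossed quads is a point of
the compact metrizable space $\mathcal H$ of Schramm and Smirnov~\cite{ss}.
Extend $Q$ to a slightly larger square, and for small $|v|$ let $Q^v$ be
its restriction to $[v,1-v]\times[-v,1+v]$. Crossing $Q^v$ becomes easier
as $v$ increases. In $\mathcal H$, the event that $Q^v$ is crossed is
closed. It lies in the interior of the corresponding event for any $v'>v$,
and it is the intersection of those events. Countably many crossing events
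generate the Borel $\sigma$-field.

We use the following known facts. Two more are recalled in
Section~\ref{polygons}.

\medskip\noindent{\bf (K1) Arms and crossings.}
For $\delta\le r\le R$ one has $\alpha_4(r,R)\asymp(r/R)^{5/4}$
\cite{sw,dglz}, so that $u_\delta\asymp\delta^{3/4}$. Five disjoint arms
with colors WWBWB have critical probability at most $C(r/R)^2$
\cite{nolin}. At $p=1/2+tu_\delta$, the crossing probability of a fixed
rectangle is bounded below for each $t$, and tends to $1$ as $t\to\infty$,
uniformly in small $\delta$~\cite{kesten,nolin}.

\medskip\noindent{\bf (K2) The near-critical limit}~\cite{gps18}.
If $b^\delta\to b$ uniformly on $D$, with $b$ bounded and continuous, then
the law of percolation in the field $b^\delta$ converges weakly on
$\mathcal H^m$. The limit depends only on $b$.

\medskip
The main theorem of~\cite{gps18} is stated for constant $b$, and variable
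rates are discussed in its Sections 10 and 13. The form above follows from
the two results on which that theorem rests. Call $x$ marked if
$(\xi_x-1/2)/u_\delta$ lies in a fixed large interval. First, the marked
sites having four critical arms to distance $\eps$ converge in law, jointly
with these values and with the graph of connections among them and the
sides of given quads \cite[Sections 4--7]{gps18}. Second, the probability
that some recoloring of the other marked sites affects a given crossing
tends to zero with $\eps$, uniformly in $\delta$ \cite[Section 8]{gps18}.
Neither result depends on which marks are switched. One switches them
according to~\eqref{model}, and in the limit almost surely no mark has the
value $b(x)+t_i$.

\subsection{Rough Fields}

Let $J$ run over the dyadic squares of side $\ell_J\le1$, and let $J^*$ be
the concentric square of side $5\ell_J$. We consider formal sums of
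continuous random functions, and their lattice approximations,
\[
\lambda=X_0+\sum_JX_J,\qquad
\lambda^\delta=X_0^\delta+\sum_{\ell_J\ge\delta}X_J^\delta .
\]
We call these \emph{admissible with exponent $s$} if the following hold.
\begin{itemize}
\item[(H1)] For each $\delta$ the terms of $\lambda^\delta$ are
independent. Each $X_J^\delta$ vanishes outside $J^*$ and has the same law
as $-X_J^\delta$.
\item[(H2)] The variables
$\sup_J\sup_x\ell_J^{\,s}|X_J^\delta(x)|$, where $x$ runs over the sites in
$D$, are tight as $\delta\to0$.
\item[(H3)] $X_0^\delta\to X_0$ and each $X_J^\delta\to X_J$, locally
uniformly, in probability.
\end{itemize}
The simplest choice is $X_J^\delta=X_J$. We do not assume stationarity or
any quantitative smoothness.

Let $P^\delta$ be the conditional law on $\mathcal H^m$, given the field,
of percolation in $\lambda^\delta$. Let $P_k$ be the limit provided by (K2)
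for the continuous field $\lambda_k=X_0+\sum_{\ell_J>2^{-k}}X_J$.

\begin{theorem}\label{main}
Suppose that the field is admissible with exponent $0<s<3/4$.
\begin{itemize}
\item[(i)] There is a random probability measure $P_\lambda$ on
$\mathcal H^m$ such that $P^\delta\to P_\lambda$ as $\delta\to0$ and
$P_k\to P_\lambda$ as $k\to\infty$, weakly, in probability. In particular,
$P_\lambda$ does not depend on the lattice approximation.
\item[(ii)] Let $q(t)$ be the $P_\lambda$-probability that a given quad is
crossed in the layer with parameter $t$. Then $0<q(t)<1$ almost surely. In
probability, $q(t)\to1$ as $t\to\infty$ and $q(t)\to0$ as $t\to-\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{gauss}
Let $0<a<3/2$ and $\beta>0$, and let $\lambda$ be the centered Gaussian
distribution with covariance $\beta^2|x-y|^{-a}$. Let
$\lambda^\delta=\varrho_\delta*\lambda$, where
$\varrho_\delta=\delta^{-2}\varrho(\cdot/\delta)$ and $\varrho$ is a
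bounded probability density supported in the unit disc. Then the
conclusions of Theorem~\ref{main} hold. The limit is a measurable function
of $\lambda$ that does not depend on $\varrho$, and $q(0)$ is a nonconstant
random variable.
\end{corollary}

The whole-plane Gaussian free field is admissible for every $s>0$; see
Section~\ref{window}. Taking all $X_J=0$ returns the near-critical ensemble
of~\cite{cfn,gps18}.

\section{Color-Symmetric Perturbations}\label{even}

In this section percolation is critical outside a small disc. The
\emph{pattern} $\pi_B$ of a coloring of a disc $B$ records the colors of
the sites of $B$ that have a neighbor outside $B$, and which pairs of them
are joined by a monochromatic path in $B$. Connections outside $B$, and the
patterns of larger discs, depend on the coloring of $B$ only through
$\pi_B$. If recoloring $B(z,r)$ can alter $\pi_{B(z,R)}$, then four arms
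cross $\An(z;r,R)$.

For a signed measure $\mu$ on colorings of $B_r$, put
\[
\|\mu\|=\sum_\pi|\mu(\pi_{B_r}=\pi)|.
\]
Let $S_R\mu$ be its extension to $B_R$ by independent fair colors. We call
$\mu$ \emph{even} if it has total mass zero and is invariant under
exchanging the two colors. The same definitions apply to \emph{pairs} of
colorings. In that case the pattern is the pair of patterns, the two
extensions are independent, and the colors are exchanged in both members at
once.

\begin{theorem}\label{key}
For every $\zeta<2$ there is a constant $C$ such that
\[
\|S_R\mu\|\le C(r/R)^\zeta\|\mu\|
\]
for all $\delta\le r\le R$ and all even $\mu$, on colorings or on pairs of
colorings of $B_r$.
\end{theorem}

\subsection{Polygons and Their Exploration}\label{polygons}

A \emph{polygon} is a finite connected set of hexagons containing $0$, with
connected complement, together with a coloring of the adjacent hexagons.
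Its \emph{corners} are the boundary vertices where this color changes. Each
corner \emph{faces} one hexagon of the polygon. An exploration step reveals
the color of such a hexagon and keeps the component of $0$ in what remains.

In the cyclic word of boundary colors, a step replaces a stretch containing
both colors by one letter. Hence the number of corners does not increase,
and each new boundary arc is joined to an old one by a path of its own
color. For a polygon $\Omega$ with four corners, a \emph{4-gon}, let
$f_\Omega$ be the indicator that a white path in $\Omega$ joins its two
white arcs. If a step leads to a 4-gon $\Omega'$, then
$f_\Omega=f_{\Omega'}$. Otherwise $f_\Omega$ does not depend on the colors
in $\Omega'$.

Given $\Omega\supset B_r$, explore outside $B_r$ until all corners face
$B_r$, and call the result $\Theta_r(\Omega)$. No step can remove a hexagon
from a subpolygon that contains $B_r$ and has all its corners facing $B_r$.
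So $\Theta_r(\Omega)$ is the largest such subpolygon, whatever the order of
the steps. Given the colors outside it, those inside are independent and
fair.

\begin{lemma}\label{five}
Let $\Omega\supset B_R$. The probability that $\Theta_r(\Omega)$ has at
least six corners, or is a 4-gon not contained in $B_R$, is at most
$C(r/R)^2$.
\end{lemma}

\begin{proof}
Each arc of $\Theta=\Theta_r(\Omega)$ touches $B_r$ and is joined to
$\partial\Omega$ by a path of its color. Six corners thus give six
alternating arms. Suppose that $\Theta$ is a 4-gon containing a path
$\Gamma$ from $B_r$ to the outside of $B_R$. Since all corners face $B_r$,
the component of $\Theta\setminus B_r$ containing $\Gamma$ is bordered by a
single arc. That arc provides an arm on each side of $\Gamma$. These two
arms are disjoint, being separated by $\Gamma$ and by an arm of the other
color. The other three arcs provide three more arms. In both cases (K1)
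applies.
\end{proof}

Let $U$ be a function on 4-gons containing $B_r$, set to zero on polygons
with fewer corners. We call $U$ \emph{harmonic outside $B_r$} if its
expectation is unchanged by every exploration step outside $B_r$. We call
it \emph{odd} if it changes sign when the boundary colors are exchanged.

For example, let $U_\mu(\Omega)$ be the integral of $f_\Omega$ when $B_r$
is colored by an even $\mu$ and the rest of $\Omega$ is critical. Then
$|U_\mu|\le\|\mu\|$, and $U_\mu$ is harmonic because $\mu$ has mass zero.
It is odd because exchanging all colors preserves $\mu$ and turns
$f_\Omega$ into $1-f_\Omega$.

To pass to the continuum, let
\[
\Delta=\{\theta_1<\theta_2<\theta_3<\theta_4<\theta_1+2\pi\},\qquad
\Sigma\theta=(\theta_2,\theta_3,\theta_4,\theta_1+2\pi).
\]
A \emph{marked domain} is a pair $(\psi,\theta)$. Here $\psi$ is univalent
on the unit disc $\DD$ with $\psi(0)=0$ and $\psi'(0)>0$, and
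$\theta\in\overline\Delta$ is taken modulo $\Sigma^2$. Its \emph{radius} is
$\psi'(0)$, and it is \emph{degenerate} if $\theta\in\partial\Delta$. We
fix a metric for locally uniform convergence of $\psi$ and convergence of
$\theta$. Marked domains with radius in a compact subinterval of
$(0,\infty)$ form a compact set.

A 4-gon defines a marked domain, with white arcs $(\theta_1,\theta_2)$ and
$(\theta_3,\theta_4)$. Exchanging its colors applies $\Sigma$. Every marked
domain is a limit of 4-gons as $\delta\to0$. For 4-gons converging to a
nondegenerate marked domain, we have two further known facts.

\medskip\noindent{\bf (K3) Cardy's formula}~\cite{smirnov,khs}.
The crossing probability converges to a continuous function of the
conformal modulus, which tends to $0$ and $1$ at the two extremes. (It is
stated in~\cite{khs} for bounded sequences. In general one cuts the domain
along a large circle. By the Russo--Seymour--Welsh (RSW) bounds, the part
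beyond the circle matters with small probability.)

\medskip\noindent{\bf (K4) Convergence to $SLE_6$}
\cite{smirnov,cn2,bcl,ks}.
Suppose that the 4-gons lie in $\DD$. Explore from corner $j$, with time
given by the decrease of the logarithm of the radius. Stop at a fixed time,
or earlier if two corners come within a fixed angle. The marked domains
converge in law to $(\psi\circ g_t^{-1},\theta(t))$, stopped likewise,
where $g_t$ is radial $SLE_6$ from $e^{i\theta_j}$. (Before a collision of
corners, chordal and radial $SLE_6$ agree up to a time change~\cite{lsw}.)
The angles have generator
\[
\mathcal L_j=3\partial_j^2+\sum_{k\ne j}c_{kj}\partial_k,\qquad
c_{kj}=\cot\frac{\theta_k-\theta_j}2 .
\]

We need two consequences of (K3).

(a) \emph{If $\Omega_n$ has a degenerate limit and $r$ is small and fixed,
the probability that $\Theta_r(\Omega_n)$ is a 4-gon tends to zero.} Indeed,
an arm from $B_r$ to the shrinking arc must cross, in uniformizing
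coordinates, a half-annulus of arbitrarily large modulus.

(b) \emph{If $\Omega_n$ and $\Omega_n'$ lie on the same lattice and have
the same nondegenerate limit, then
$\PP(f_{\Omega_n}\ne f_{\Omega_n'})\to0$.} To see this, map $\Omega_n$ onto
a rectangle. Remove strips of width $\eta$ along the black sides, which
makes crossing harder. Then remove such strips along the white sides, which
makes it easier. Each operation is monotone, so by (K3) it changes the
crossing event with probability $o_\eta(1)$ as $n\to\infty$. Do the same
for $\Omega_n'$. The two resulting quads approach one smooth quad compactly
inside the limit domain. Both lie between a slightly harder and a slightly
easier smooth quad, and (K3) applies once more.

\begin{lemma}\label{cont}
There is a constant $C$ with the following property. For each
$\eps<1/100$ there is $\eta>0$ such that
\[
|U(\Omega)-U(\Omega')|\le C\eps^2
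\]
whenever $\delta\le\eta$, the 4-gons $\Omega,\Omega'$ have radii in
$[1/2,2]$ and distance at most $\eta$, and $U$ is harmonic outside $B_\eps$
and bounded by $1$ on their subpolygons.
\end{lemma}

\begin{proof}
By compactness it suffices to consider two sequences with a common limit.
If the limit is degenerate, both values tend to zero by (a). Suppose that
it is not.

By Koebe's theorem both 4-gons contain $B_{1/9}$. Color them by the same
configuration. Regard $B_{1/10}$ as a polygon with the boundary colors of
that configuration, and put $\Theta=\Theta_{2\eps}(B_{1/10})$. If $\Theta$
is a 4-gon then, given the colors outside it, $f_\Omega$ is either constant
or equal to $f_\Theta$. Let $\chi_\Omega$ be the indicator that $\Theta$ is
a 4-gon and the second case occurs.

By maximality, $\Theta\subset\Theta_{2\eps}(\Omega)$, with equality if the
latter is contained in $B_{1/10}$. If $\Theta_{2\eps}(\Omega)$ has fewer
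than four corners, then $\chi_\Omega=0$. Lemma~\ref{five} therefore gives
\[
U(\Omega)=\EE\,U(\Theta_{2\eps}(\Omega))
=\EE[\chi_\Omega U(\Theta)]+O(\eps^2),
\]
and likewise for $\Omega'$.

Let $p(\Theta)$ be the crossing probability of $\Theta$. By harmonicity,
$|U(\Theta)|$ is at most the probability that all four arcs of $\Theta$
have arms to $B_\eps$. Two white arms and a white circuit in
$\An(0;\eps,2\eps)$ give a white crossing, and the same holds for black.
The Harris and RSW inequalities yield
\[
|U(\Theta)|\le C\min\{p(\Theta),1-p(\Theta)\}.
\]
When $\chi_\Omega\ne\chi_{\Omega'}$, the conditional probability that
$f_\Omega\ne f_{\Omega'}$ is at least this minimum. Hence
$|U(\Omega)-U(\Omega')|\le C\eps^2+C\,\PP(f_\Omega\ne f_{\Omega'})$, and
(b) completes the proof.
\end{proof}

\subsection{Decay in the Continuum}

Let $\theta(t)$ be the diffusion with generator
$\mathcal L=\frac14\sum_j\mathcal L_j$, killed on $\partial\Delta$. Put
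\[
H(\theta)=\prod_{j<k}\Big(\sin\frac{\theta_k-\theta_j}2\Big)^{1/3}.
\]
We have $\partial_j\log H=\frac16\sum_{k\ne j}c_{jk}$ and
$\partial_j^2\log H=-\frac1{12}\sum_{k\ne j}(1+c_{jk}^2)$. Together with
the identity $c_{jk}c_{jl}+c_{kj}c_{kl}+c_{lj}c_{lk}=-1$, these give
\begin{equation}\label{eigen}
\mathcal L_jH=-\tfrac54H\qquad(1\le j\le4).
\end{equation}

\begin{lemma}\label{dyson}
If $G$ is bounded, $G\circ\Sigma=-G$ and $T\ge1$, then
\[
\big|\EE_\theta[G(\theta(T));\ \text{not killed}]\big|
\le Ce^{-2T}\sup|G|.
\]
\end{lemma}

\begin{proof}
By~\eqref{eigen}, the expectation equals
$e^{-5T/4}H(\theta)\widetilde P_TV(\theta)$. Here $V=G/H$, and
$\widetilde P$ is the semigroup of the noncolliding diffusion
\[
d\theta_j=\sqrt{3/2}\,dB_j+\tfrac12\sum_{k\ne j}c_{jk}\,dt .
\]
This diffusion is reversible for the finite measure $H^4d\theta$ on
$\Delta/\Sigma^4$. In the corresponding $L^2$ space,
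$\|V\|_2\le C\sup|G|$.

The mean angle $\bar\theta$ is a Brownian motion of variance $3t/8$,
independent of the vector $y=(\theta_j-\bar\theta)_j$. Drive two copies of
$y$ by the same noise, and let $w$ be their difference. Since $\cot(x/2)$
has derivative at most $-1/2$,
\[
\frac d{dt}\,\frac{|w|^2}2\le-\frac14\sum_{j<k}(w_j-w_k)^2=-|w|^2 .
\]
So the reversible process $y$ has spectral gap at least $1$.

Write $V=\sum_{n\in\mathbb Z}V_n(y)e^{in\bar\theta}$. The map $\Sigma$ adds
$\pi/2$ to $\bar\theta$ and preserves the invariant law of $y$. Since
$V\circ\Sigma=-V$, the function $V_n$ has mean zero unless $n\equiv2$
modulo $4$. Thus the modes with $|n|\le1$ decay at rate at least $1$. The
others decay at rate at least $3n^2/16\ge3/4$. Hence
$\|\widetilde P_tV\|_2\le e^{-3t/4}\|V\|_2$.

It remains to pass from $L^2$ to $L^\infty$. The drift is monotone, so an
additional bounded drift makes two copies, started a bounded distance
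apart, meet by time $1$. Girsanov's theorem and the Cauchy--Schwarz
inequality give the Harnack inequality
$|\widetilde P_1F(\theta)|^2\le C\widetilde P_1(F^2)(\theta')$ (compare
\cite{wang}). Integrating over $\theta'$ yields
$\|\widetilde P_1F\|_\infty\le C\|F\|_2$. Take
$F=\widetilde P_{T-1}V$.
\end{proof}

Let $\mathcal D_L$ be the compact set of marked domains with
$\psi(\DD)\subset\DD$ and radius at least $e^{-L}$. A function $U$ on
$\mathcal D_L$ is \emph{$SLE$-harmonic} if it is continuous, vanishes on
degenerate domains, and is a martingale under each of the four evolutions
in (K4), stopped at a collision or at radius $e^{-L}$. It is odd if
$U(\psi,\Sigma\theta)=-U(\psi,\theta)$.

This class is conformally invariant. If $\varphi:\DD\to\DD$ is univalent
with $\varphi(0)=0$ and $\varphi'(0)=e^{-T}$, then
$U(\varphi\circ\psi,\theta)$ is $SLE$-harmonic on $\mathcal D_{L-T}$.

Lemma~\ref{cont} also applies to these functions, for the following reason.
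Take $r>e^{-L}$. The function
$U_\delta(\Omega)=\EE\,U(\Theta_r(\Omega))$ is harmonic outside $B_r$. We
claim that $U_\delta(\Omega_\delta)\to U(\Omega)$ whenever 4-gons
$\Omega_\delta\subset\DD$ converge to a domain $\Omega$ containing the
closed disc of radius $r$.

Fix $r'\in(e^{-L},r)$ and $\eta>0$. Explore one corner until the radius
reaches $r'$ or two corners come within angle $\eta$. By (K4) and
compactness, this changes the expectation of $U$ by $o(1)$, uniformly in
the initial 4-gon. By the Markov property, the same is true for any earlier
stopping time. A corner facing $B_r$ remains a corner, so four such
explorations produce $\Theta_r$, unless two corners come within angle
$\eta$ first. In that event $U$ is small by continuity and $U_\delta$ is
small by (a). Letting $\delta\to0$ and then $\eta\to0$ proves the claim.

\begin{lemma}\label{decay}
Let $M(L)$ be the supremum of $|U(\mathrm{id},\theta)|$ over $\theta$ and
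over odd $SLE$-harmonic functions $U$ on $\mathcal D_L$ bounded by $1$.
Then $M(L)\le C_\zeta e^{-\zeta L}$ for every $\zeta<2$.
\end{lemma}

\begin{proof}
Fix large $T$ and $T'$, and let $U$ be as in the statement. Put
$G(\theta)=U(e^{-T}\mathrm{id},\theta)$. Conformal invariance gives
$|G|\le M(L-T)$.

We first show that $U$ at radius $e^{-T}$ is nearly a function of the
angles alone. For $\varphi$ of radius $e^{-T}$, the function
\[
W(\psi,\theta)=U(\varphi\circ\psi,\theta)-U(e^{-T}\psi,\theta)
\]
is odd and $SLE$-harmonic. By the martingale property, its maximum modulus
on $\mathcal D_{L-T-T'}$ is attained at the smallest radius. Take $\psi$ of
that radius, and magnify $\varphi\circ\psi$ and $e^{-T}\psi$ to radius $1$.
Koebe's distortion bounds give $e^T\varphi(z)=z+O(z^2)$. So the distance
between the two magnified domains tends to zero as $L\to\infty$, uniformly
in $\varphi$ and $\psi$. Lemma~\ref{cont} with $\eps=2e^{-T'}$ shows that
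$|W|\le Ce^{-2T'}$ on $\mathcal D_{L-T-T'}$ once $L\ge L_0(T,T')$. Applying
the definition of $M$ to $W$, we get
\begin{equation}\label{shape}
|U(\varphi,\theta)-G(\theta)|\le Ce^{-2T'}M(L-T-T').
\end{equation}

Now start from $(\mathrm{id},\theta)$ and evolve the four corners in turn,
each for time $T/(4n)$, for $n$ rounds. Along this process $U$ is a
martingale. As $n\to\infty$ the angles converge to the
$\mathcal L$-diffusion, up to the first time they come within any fixed
distance of $\partial\Delta$. Paths that come close to $\partial\Delta$
contribute negligibly to $\EE\,G(\theta(T))$. Indeed, $H$ is a
supermartingale by~\eqref{eigen}, and $|G|\le\eta+C_{\eta}H$ for every
$\eta>0$. So~\eqref{shape} and Lemma~\ref{dyson} imply
\[
M(L)\le Ce^{-2T}M(L-T)+Ce^{-2T'}M(L-T-T')\qquad(L\ge L_0),
\]
with $C$ independent of $T$ and $T'$.

Choose $T$ so that $Ce^{-(2-\zeta)T}\le1/2$. Then choose $T'$ so that
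$Ce^{\zeta T}e^{-(2-\zeta)T'}\le1/2$. Since $M\le1$, induction shows that
$e^{\zeta L}M(L)$ is bounded.
\end{proof}

\subsection{Return to the Lattice}

\begin{proof}[Proof of Theorem~\ref{key}]
We may assume that $\zeta>0$ and $\|\mu\|=1$. We first prove
\begin{equation}\label{gon}
|U_\mu(\Omega)|\le C(r/R)^\zeta
\qquad\text{for all 4-gons }\Omega\supset B_R.
\end{equation}

Suppose that this fails along a sequence $\mu_n$ on $B_{r_n}$. Let $N_n(R)$
be the supremum of $|U_{\mu_n}|$ over 4-gons containing $B_R$. Passing to a
subsequence, let $R_n$ be the first number of the form $2^jr_n$ with
$(R_n/r_n)^\zeta N_n(R_n)\ge n$. Since $N_n\le1$, we have
$R_n/r_n\to\infty$. Rescale so that $R_n=1$, and put
$U_n=U_{\mu_n}/N_n(1)$. The lattice spacing and $r_n$ now tend to zero. By
the choice of $R_n$,
\begin{equation}\label{growth}
|U_n|\le C\eps^{-\zeta}\quad\text{on 4-gons containing }B_\eps,
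\qquad r_n\le\eps\le1 .
\end{equation}

Some 4-gon containing $B_1$ has $|U_n|\ge1/2$. Explore it down to $B_\eps$.
By Lemma~\ref{five}, the outcomes not contained in $B_{1/2}$ contribute at
most $C\eps^{2-\zeta}$. So for a small fixed $\eps_0$ there are 4-gons
between $B_{\eps_0}$ and $B_{1/2}$ on which $|U_n|\ge1/4$.

Take two sequences of 4-gons with the same limit. By Lemma~\ref{cont},
suitably rescaled, and by~\eqref{growth}, the values of $U_n$ on them
differ asymptotically by at most a constant times $\eps^{2-\zeta}$, for
every small $\eps$. The difference therefore tends to zero. A diagonal
argument gives a subsequence and a continuous function $U$ on
$\bigcup_L\mathcal D_L$ such that $U_n(\Omega_n)\to U(\Omega)$ whenever
$\Omega_n\to\Omega$.

The function $U$ is odd and not identically zero. It vanishes on degenerate
domains by (a), is $SLE$-harmonic by (K4), and is bounded by
$Ce^{\zeta L}$ on $\mathcal D_L$. Conformal invariance then gives
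\[
|U(\psi,\theta)|\le Ce^{\zeta L}M(L+\log\psi'(0)).
\]
The right side tends to zero as $L\to\infty$, by Lemma~\ref{decay} with an
exponent in $(\zeta,2)$. This contradiction proves~\eqref{gon}.

Next let $h$ be a function of $\pi_{B_R}$ with $|h|\le1$. We may assume
that $R\ge4r$. Reveal the colors outside $B_{R/2}$. Explore the polygon
$B_{R/2}$ down to the radii $R_j=2^{-j}R\ge r$ in turn. Stop at the first
$j$ for which there are at most four corners. By Lemma~\ref{five}, stage
$j$ is reached with probability at most $C4^{-j}$.

If we stop with fewer than four corners, $h$ is already determined and its
integral against $\mu$ vanishes. If we stop at a 4-gon $\Theta$, then $h$
is an affine function of $f_\Theta$, and~\eqref{gon} bounds its integral by
$C(r/R_j)^\zeta$. We fail to stop with probability at most $C(r/R)^2$, and
the integral is then at most $1$. Hence
\[
|S_R\mu(h)|\le C\sum_j4^{-j}(2^jr/R)^\zeta+C(r/R)^2\le C(r/R)^\zeta .
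\]
This proves the theorem for single colorings.

For pairs, view the extension as a Markov kernel $S$ from patterns of $B_r$
to patterns of $B_R$. Write $S=S^0+S'$, where $S^0$ ignores its input and
returns the critical law. By (K1), $S'$ has norm at most $C(r/R)^{5/4}$.
Expand $(S\otimes S)\mu$ into four terms. The term $S^0\otimes S^0$
vanishes because $\mu$ has mass zero. Each mixed term involves only one
marginal of $\mu$, which is even, so the first part applies. The term
$S'\otimes S'$ has norm at most $C(r/R)^{5/2}$.
\end{proof}

\section{Pivotal Hexagons in a Rough Field}\label{pivotal}

In this section we show that a rough field enlarges four-arm probabilities
by at most a constant factor, on average. We show at the same time that the
sign of a small piece of the field is nearly uncorrelated with pivotality
at much larger scales. Fix exponents $s<\sigma<\sigma'<3/4$ and a number
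$A$. Constants may depend on these and on $m$, but not on $\delta$.

An \emph{environment} consists of signs $\epsilon_J$, for
$\delta\le\ell_J\le1$, and two \emph{replicas}. Each sign is either uniform
and independent of the others, or \emph{frozen} at a fixed value. Each
replica has its own deterministic functions $\phi_J$ and
$b_1\le\dots\le b_m$, with
\[
|\phi_J|\le A\ell_J^{-s}\,\mathbf 1_{J^*},\qquad |b_i|\le A,
\]
and its own independent labels. A site $y$ is white in layer $i$ of that
replica when its label is at most
\[
\tfrac12+u_\delta\Big(b_i(y)+\sum_J\epsilon_J\phi_J(y)\Big).
\]
This number is $1/2+O(\delta^{3/4-s})$, so it lies in $(0,1)$ for small
$\delta$. Here $\EE$ averages over both signs and labels. The pattern of a
disc now lists the patterns of all layers of both replicas.

The environment is \emph{free} in a region if no sign with $J^*$ inside
that region is frozen. Suppose that it is free in several disjoint regions,
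and condition on all signs except those with $J^*$ inside one of them. Then
the colorings of these regions and of their complement become independent,
and each region carries an environment that is free in it. We call this
\emph{separating} the regions.

Fix a replica. Let $\partial_yh$ be the value of $h$ with $y$ white in all
its layers, minus the value with $y$ black in all of them. Let
$\partial_{y,i}h$ be the difference obtained by switching $y$ in layer $i$,
with $y$ black in the lower layers and white in the higher ones. Thus
$\partial_y=\sum_i\partial_{y,i}$. If the functions of the environment
depend on a parameter $\tau$, Russo's formula reads
\begin{equation}\label{russo}
\frac d{d\tau}\EE h=u_\delta\sum_{\rm replicas}\sum_y
\Big(\sum_J\dot\phi_J(y)\,\EE[\epsilon_J\partial_yh]
+\sum_i\dot b_i(y)\,\EE[\partial_{y,i}h]\Big).
\end{equation}

We define two suprema.
\begin{itemize}
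\item $\sa(r,R)$ is the supremum of the probability that some layer has
four arms across $\An(z;r,R)$, over $z$ and over environments free in that
annulus.
\item $\se(\ell,R)$ is the supremum of $|\EE[\epsilon_J\partial_yh]|$ over
sites $y$, squares with $\ell_J=\ell$ and $y\in J^*$, environments free in
$B(y,R)$, and functions $h$ of $\pi_{B(y,R)}$ with $|h|\le1$.
\end{itemize}
Both decrease in $R$, by conditioning. Also
$\se(\ell,R)\le2\,\sa(\delta,R)$, and the same bound holds for
$|\EE\,\partial_{y,i}h|$.

\begin{proposition}\label{stable}
There are $K_0$ and $\rho_0>0$ such that, for small $\delta$ and
$\delta\le r\le R\le\rho_0$,
\begin{equation}\label{bounds}
\sa(r,R)\le K_0\Big(\frac rR\Big)^{5/4},\qquad
\se(\ell,R)\le K_0\Big(\frac\delta R\Big)^{5/4}
\Big(1\wedge\frac\ell R\Big)^{\sigma}.
\end{equation}
\end{proposition}

\begin{proof}
Let $K=K(\rho)\ge1$ be the least constant for which~\eqref{bounds} holds
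when $R\le\rho\le1$. We have $K(\delta)\le2$, and monotonicity gives
$K(2\rho)\le4K(\rho)$. We shall prove
\begin{equation}\label{boot}
K\le C_0+\tfrac12K+C_1\rho^{3/4-s}K^3 .
\end{equation}
This suffices. Take $K_0=4C_0+2$. If $K(\rho/2)\le K_0$, then
$K(\rho)\le4K_0$, and~\eqref{boot} improves this to $K(\rho)\le K_0$ as
long as $\rho\le\rho_0$.

Since $\sigma>s$ and boundedly many $J^*$ of each size contain a given
point,
\begin{equation}\label{effective}
\sum_J|\phi_J(y)|\,(1\wedge\ell_J/d)^\sigma\le Cd^{-s}
\qquad(\delta\le d\le1).
\end{equation}
In this sense the field acts at distance $d$ as if it were bounded by
$d^{-s}$.

\smallskip\noindent\emph{The bound on $\sa$.}
Assume $R\ge100r$, the other case being trivial. Let $h$ be the indicator
of four arms across $\An(z;r,R)$ in one given layer. Equivalently, two
distinct white clusters of the annulus cross it, so $h$ depends on any
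interior disc only through its pattern. Multiply all $\phi_J$ and $b_i$ by
$\tau\in[0,1]$ on $\An(z;4r,R/4)$. At $\tau=0$, (K1) gives
$\EE h\le C(r/R)^{5/4}$.

For $y$ in this smaller annulus put $d=|y-z|$. Separate the regions
$B(y,d/4)$, $\An(z;r,d/2)$ and $\An(z;2d,R)$. The function $h$ vanishes
unless both annuli have four arms. Therefore
\[
|\EE[\epsilon_J\partial_yh]|\le\se(\ell_J,d/4)\,\sa(r,d/2)\,\sa(2d,R).
\]
The terms with $\partial_{y,i}$ satisfy this bound with $2\sa(\delta,d/4)$
in place of $\se$. By \eqref{russo} and~\eqref{effective},
\[
\Big|\frac d{d\tau}\EE h\Big|
\le CK^3\Big(\frac rR\Big)^{5/4}\sum_yu_\delta\Big(\frac\delta d\Big)^{5/4}d^{-s}
\le CK^3R^{3/4-s}\Big(\frac rR\Big)^{5/4},
\]
where we used $u_\delta\delta^{5/4}\asymp\delta^2$. Summing over layers,
\begin{equation}\label{stepA}
\sa(r,R)\le(C+C\rho^{3/4-s}K^3)(r/R)^{5/4}.
\end{equation}

\smallskip\noindent\emph{The bound on $\se$.}
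Let $\Lambda$ be a large constant, to be fixed below. Consider
$\EE[\epsilon_I\partial_yh]$ with $\ell_I=\ell$. If $8\ell>R/\Lambda$, the
inequality $\se\le2\sa$ and~\eqref{stepA} give a bound of the form required
in \eqref{boot}. Otherwise $I^*\subset B(y,R/\Lambda)$.

Let $\mathcal J$ be the set of squares with
$J^*\not\subset B(y,R/\Lambda)$. In both replicas, multiply the $b_i$ and
the $\phi_J$ with $J\in\mathcal J$ by $\tau$ on $B(y,R/4)$.

At $\tau=0$, the layers of each replica coincide in $B(y,R/4)$, and the
annulus $\An(y;R/\Lambda,R/4)$ is critical. The functional
$\EE[\epsilon_I\partial_y\,\cdot\,]$ defines a signed measure on pairs of
colorings of $B(y,R/\Lambda)$. This measure has mass zero and norm at most
$\se(\ell,R/\Lambda)$. It is even, since reversing all signs and colors in
this disc preserves the law and reverses both $\epsilon_I$ and
$\partial_y$. Condition on the signs in $\mathcal J$ and on the colors
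outside $B(y,R/4)$. Theorem~\ref{key} with $\zeta=5/4+\sigma'$ gives, at
$\tau=0$,
\[
|\EE[\epsilon_I\partial_yh]|\le C\Lambda^{-5/4-\sigma'}\se(\ell,R/\Lambda)
\le C\Lambda^{\sigma-\sigma'}K
\Big(\frac\delta R\Big)^{5/4}\Big(\frac\ell R\Big)^\sigma .
\]
Fix $\Lambda$ so that $C\Lambda^{\sigma-\sigma'}\le1/2$.

Now apply~\eqref{russo} to $\epsilon_I\partial_yh$. For $y'\in B(y,R/4)$
put $d=|y-y'|\vee\delta$. If $d>10\delta$, separate $B(y,d/3)$,
$B(y',d/3)$ and $\An(y;2d,R)$. Given the colors outside the two discs, $h$
is a bounded function of their two patterns. It is constant unless the
annulus has four arms in some layer. We integrate it against a product of
two signed measures, and so
\begin{align*}
|\EE[\epsilon_I\epsilon_J\partial_y\partial_{y'}h]|
&\le\se(\ell,d/3)\,\se(\ell_J,d/3)\,\sa(2d,R)\\
&\le CK^3\Big(\frac\delta R\Big)^{5/4}\Big(\frac\delta d\Big)^{5/4}
\Big(\frac\ell d\Big)^\sigma\Big(1\wedge\frac{\ell_J}d\Big)^\sigma .
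\end{align*}
For $d\le10\delta$ the last bound follows from the trivial estimate
$4\sa(10\delta,R)$. The terms with $\partial_{y',i}$ satisfy the same bound
without its last factor.

We also have
\[
\sum_i|b_i(y')|+\sum_{J\in\mathcal J}|\phi_J(y')|(1\wedge\ell_J/d)^\sigma
\le C_\Lambda R^{-s}.
\]
For $d\ge R/(2\Lambda)$ this follows from~\eqref{effective}. For smaller
$d$, every $J\in\mathcal J$ with $y'\in J^*$ has
$\ell_J\ge R/(16\Lambda)$. The derivative in $\tau$ is therefore at most
\[
C_\Lambda K^3R^{-s}\Big(\frac\delta R\Big)^{5/4}\ell^\sigma
\int_{|w|\le R}|w|^{-5/4-\sigma}\,d^2w
\le C_\Lambda K^3R^{3/4-s}\Big(\frac\delta R\Big)^{5/4}
\Big(\frac\ell R\Big)^\sigma .
\]
The integral converges because $\sigma<3/4$. This proves~\eqref{boot}.
\end{proof}

\section{Removing the Small-Scale Cutoff}\label{cutoff}

In this section we show that the fine part of the field has little effect
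on crossings, even when the field is held fixed. We then deduce
Theorem~\ref{main}(i).

Take quads $Q_1,\dots,Q_N$ and layers $i_1,\dots,i_N$. Let $f^v$ be the
indicator that each $Q_j^v$ is crossed in layer $i_j$. Consider one replica
of an environment with no frozen signs. Let $\Phi(v)$ be the conditional
expectation of $f^v$ given the signs. Let $\Phi'(v)$ be the same quantity
after deleting all $\phi_J$ with $\ell_J\le\ell_0$.

\begin{proposition}\label{remove}
Suppose that the deleted functions satisfy $|\phi_J|\le A'\ell_J^{-s}$,
with $A'\le A$. For $v<v'$ and small $\delta$,
\[
\EE\big(\Phi(v)-\Phi'(v')\big)_++\EE\big(\Phi'(v)-\Phi(v')\big)_+
\le C\big(A'\ell_0^{\sigma-s}\big)^{1/2}.
\]
The constant may depend on $A$, the quads, $v$ and $v'$, but not on
$\delta$, $A'$ or $\ell_0$.
\end{proposition}

\begin{proof}
First fix $f=f^v$, and delete the functions only on a set $D'\subset D$ at
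distance at least $\eta$ from the boundaries of the quads. Call the
conditional expectations before and after this deletion $F$ and $F'$.

Each of $\EE F^2$, $\EE FF'$ and $\EE F'^2$ is the expectation of the
product $h$ of the values of $f$ in two replicas. For $y\in D'$ and
$R=\min(\rho_0,\eta/2)$, this product depends on $B(y,R)$ only through its
pattern. Perform the deletion continuously, in one replica at a time. By
\eqref{russo} and Proposition~\ref{stable},
\begin{align*}
\EE(F-F')^2&\le|\EE F^2-\EE FF'|+|\EE FF'-\EE F'^2|\\
&\le Cu_\delta\sum_{y\in D'}\sum_{\ell\le\ell_0}A'\ell^{-s}\se(\ell,R)
\le CA'\ell_0^{\sigma-s},
\end{align*}
where $\ell$ runs over dyadic scales.

To deal with the boundaries, choose $v=v_1<\dots<v_{2N+1}=v'$. A point lies
on $\partial Q_j^w$ for at most two values of $w$. By compactness there are
$\eta>0$ and a partition $D_1,\dots,D_{2N+1}$ of $D$ such that $D_n$ is at
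distance at least $\eta$ from every $\partial Q_j^{v_n}$. Delete the
functions on $D_1,D_2,\dots$ in turn. At the $n$th step apply the estimate
above to $f^{v_n}$, and then use $f^{v_n}\le f^{v_{n+1}}$. This bounds the
first term. Restoring the functions in the same order bounds the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Only the field in $D$ matters. By (H1) we may write
$X_J^\delta=\epsilon_J\phi_J$, with independent uniform signs that are
independent of the $\phi_J$ and of $X_0^\delta$. Condition on the $\phi_J$
and on $X_0^\delta$, and put $b_i=X_0^\delta+t_i$. By (H2) and (H3), this
defines an environment with probability as close to $1$ as we like, if $A$
is large.

Let $P_k^\delta$ be the conditional law obtained by keeping only
$X_0^\delta$ and the terms with $\ell_J>2^{-k}$. Let $\mathrm d$ be a
bounded metric for weak convergence on $\mathcal H^m$. We claim that
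\begin{equation}\label{cauchy}
\lim_{k\to\infty}\limsup_{\delta\to0}\EE\,\mathrm d(P^\delta,P_k^\delta)=0 .
\end{equation}

Take any $k_n\to\infty$ and $\delta_n\to0$. By Proposition~\ref{remove},
there is a subsequence along which, almost surely,
\[
\limsup_n\big[P^{\delta_n}(f^v)-P_{k_n}^{\delta_n}(f^{v'})\big]\le0 ,
\]
and the same holds with the two measures exchanged. We can arrange this
simultaneously for all rational $0<v<v'$ and all finite choices of layers
and of quads from a countable generating family.

Let $(P,P')$ be any limit point of the pair of measures. The event
$\{f^0=1\}$ lies in the interior of $\{f^v=1\}$, and $\{f^{v'}=1\}$ is
closed. The portmanteau theorem gives $P(f^0)\le P'(f^{v'})$. Letting
$v'\downarrow0$ gives $P(f^0)\le P'(f^0)$, and the reverse inequality
follows in the same way. These events form a generating $\pi$-system, so
$P=P'$. By compactness the distance tends to zero along the subsequence,
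which proves~\eqref{cauchy}.

By (H3) and (K2), $P_k^\delta\to P_k$ in probability for each $k$. Together
with~\eqref{cauchy}, this shows that $(P_k)$ is Cauchy in probability and
that $P^\delta$ converges to its limit.
\end{proof}

\section{The Scaling Window and Gaussian Fields}\label{window}

The rough part of the field has strength $\rho^{3/4-s}$ at scale $\rho$. At
small scales it is therefore dominated by a constant shift of $\lambda$ of
order $\rho^{-3/4}$. We use this to prove that the limit is nondegenerate.

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
As in Section~\ref{cutoff}, we may work in an environment with a fixed
bound $A$. Let $\rho$ be small and dyadic, and put $t=t_0\rho^{-3/4}$ with
$t_0\ge0$. Use horizontal and vertical $3\rho\times\rho$ rectangles as the
bonds of a coarse square lattice, in the usual way. Then lengthwise white
crossings of the rectangles along a coarse path join into a white path.

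Condition on the signs with $\ell_J>\rho$, and magnify by $1/\rho$. We have
$u_\delta\asymp\rho^{3/4}u_{\delta/\rho}$. After magnification, the shift
$t$, the function $X_0^\delta$ and the conditioned terms together contribute
at least $ct_0-1$ to the field, if $\rho$ is small. By monotonicity we may
replace them by this constant. The remaining terms satisfy the hypothesis
of Proposition~\ref{remove} with $\ell_0=1$ and $A'\le C\rho^{3/4-s}$.

So, given all signs, each rectangle is crossed with at least the
probability of crossing a slightly harder rectangle in the constant field
$ct_0-1$, up to an error. The mean of this error tends to zero with $\rho$,
uniformly in small $\delta$ and in the conditioned signs. Rectangles
further apart than $C\rho$ involve disjoint sets of labels and of
unconditioned signs.

Take $t_0=0$. By (K1) there is $c_0>0$ such that each rectangle is
\emph{good}, meaning that its conditional crossing probability is at least
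$c_0$, with probability tending to $1$ as $\rho\to0$. A Peierls argument
shows that, with probability tending to $1$, some chain of good rectangles
forces a crossing of $Q$. On that event the Harris inequality bounds the
conditional crossing probability of $Q$ below by $c_0^{C/\rho^2}$, for all
small $\delta$. The crossing event is closed, so this bound passes to the
limit. Thus $q(0)>0$ almost surely. Any fixed $t$ can be absorbed into
$X_0$.

Next take $t_0$ large and fixed. By (K1), each rectangle is then crossed
with probability close to $1$, on average over the unconditioned signs. The
Peierls argument gives $\EE q(t_0\rho^{-3/4})\to1$ as $\rho\to0$. By
monotonicity, $q(t)\to1$ in probability.

The remaining two statements follow by applying the same arguments to black
crossings that block $Q^v$, for a small $v>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gauss}]
Let $\kappa\ge0$ be a nonzero smooth radial function supported in $\DD$,
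and let $W$ be white noise on $\mathbb C\times(0,\infty)$. The field
\begin{equation}\label{noise}
\lambda(x)=c\int\kappa\Big(\frac{x-w}\ell\Big)\ell^{-(3+a)/2}\,W(dw,d\ell)
\end{equation}
has covariance
$c^2\int_0^\infty(\kappa*\kappa)((x-y)/\ell)\,\ell^{-1-a}d\ell$. This
equals $\beta^2|x-y|^{-a}$ for a suitable $c$.

Let $X_0$ be the part of~\eqref{noise} with $\ell>1$. Let $X_J$ be the part
with $w\in J$ and $\ell_J/2<\ell\le\ell_J$. These are independent,
symmetric and smooth. The variables $\ell_J^{a/2}\sup|X_J|$ are identically
distributed, with Gaussian tails. Hence
$\sup_J\ell_J^{\,s}\sup_D|X_J|<\infty$ almost surely, for any
$s\in(a/2,3/4)$.

Put $X_0^\delta=\varrho_\delta*X_0$, and $X_J^\delta=\varrho_\delta*X_J$
for $\ell_J\ge2\delta$. For $\delta\le\ell_J<2\delta$ put
\[
X_J^\delta=\varrho_\delta*\sum_{J'\subset J}X_{J'} .
\]
These last terms are supported in $J^*$. Their values at sites are Gaussian
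with variance at most $C\delta^{-a}$, so a union bound gives (H2) for them
too. Conditions (H1) and (H3) are immediate, and the terms add up to
$\varrho_\delta*\lambda$. Theorem~\ref{main} applies. Its limit does not
depend on $\varrho$, and it is measurable with respect to $\lambda$ because
each $P^\delta$ is.

Finally, let $\chi$ be smooth, compactly supported and equal to $1$ near
$\overline D$. The spectral density of $\lambda$ is a multiple of
$|k|^{a-2}$, so $\chi$ belongs to the Cameron--Martin space. The laws of
$\lambda$ and $\lambda+t\chi$ are therefore equivalent. Convergence in
probability survives an equivalent change of measure. It follows that
$q(t)$ for the field $\lambda$ almost surely equals $q(0)$ for the field
$\lambda+t\chi$. If $q(0)$ were almost surely constant, every $q(t)$ would
equal the same constant. This contradicts Theorem~\ref{main}(ii).
\end{proof}

For $a=0$, recenter the part $\ell>1$ of~\eqref{noise} so that it vanishes
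at the origin. The result is a multiple of the whole-plane Gaussian free
field, with a particular choice of additive constant. The same verification
shows that it is admissible for every $s>0$.

We end by restating Corollary~\ref{gauss} in lattice units. Take
$\beta=1$ and put $Z=\varrho*\lambda$, a stationary Gaussian field with
covariance asymptotic to $|x-y|^{-a}$. Consider percolation on the unit
lattice with $p(x)=1/2+\eps Z(x)$, truncated to $[0,1]$. By scaling, this
is the model~\eqref{model} with $t=0$ when
$\eps=u_\delta\delta^{-a/2}\asymp\delta^{3/4-a/2}$. Weak disorder thus
produces a nondegenerate random scaling limit on the scale of
$\eps^{-4/(3-2a)}$ lattice spacings, for every $0<a<3/2$. This is the
crossover length predicted by the Weinrib--Halperin argument.

\end{document}
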